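\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\opt}{OPT}
\DeclareMathOperator{\conv}{conv}

\title{Geometric Set Cover and Hitting Sets in $\R^3$:\\
Tight Epsilon-Nets for Polytopes and Unit Balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Consider a finite point set in $\R^3$ and a family of translates of a body $T$. When $T$ is a fixed polytope, Laue (2008) found epsilon-nets of size $O(\frac1\eps)$ and constant-factor approximations for hitting set and set cover, with constants that depend on the shape of $T$. He asked whether a constant factor is also possible for the unit ball.

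We prove the sharp form of his net bound. If $T$ is any union of $k\ge2$ tetrahedra, there are epsilon-nets of size $O(\frac{k\log k}{\eps})$, and this is optimal. Even convex polytopes with $k$ vertices can require size $\Omega(\frac k\eps)$. For unit balls we prove the tight bound $\Theta(\frac1\eps\log\frac1\eps)$, and we answer Laue's question in the negative: hitting set and set cover are NP-hard to approximate within any constant factor.
\end{abstract}

\section*{Introduction}

Let $P$ be a set of $n$ points in $\R^3$ and let $\mathcal T$ be a finite family of translates of a body $T$. The \emph{hitting set problem} asks for a smallest subset of $P$ that meets every member of $\mathcal T$. The \emph{set cover problem} asks for a smallest subfamily of $\mathcal T$ that covers $P$. We study how the difficulty of these problems depends on $T$.

For general set systems, logarithmic approximation factors cannot be avoided under standard complexity assumptions~\cite{LY94,F98}. In geometry one can often do better by using epsilon-nets. A set $S\subseteq P$ is an \emph{$\eps$-net} for a family of ranges if it meets every range that contains at least $\eps n$ points of $P$. Families of bounded VC-dimension, such as balls in $\R^3$, have nets of size $O(\frac1\eps\log\frac1\eps)$~\cite{HW87}, which give $O(\log\opt)$-approximations. Efficiently computable nets of size $g/\eps$ give $O(g)$-approximations~\cite{BG95,ERS05}. Halfspaces in $\R^3$ have nets of size $O(\frac1\eps)$~\cite{MSW90}. Pach and Tardos~\cite{PT13} showed that the logarithm is needed for halfspaces in $\R^4$ and for the dual set system of axis-parallel rectangles.

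Laue~\cite{L08} proved that translates of a polytope $T\subseteq\R^3$, convex or not, have nets of size $O(\frac1\eps)$. His constant depends on the shape of $T$. If $T$ is a union of $k$ tetrahedra, applying his theorem to each of them and using affine invariance gives $O(k^2/\eps)$. He left open whether unit balls in $\R^3$ admit a constant-factor approximation.

For balls in $\R^3$ of arbitrary radii, Mustafa and Varadarajan~\cite{MV17} asked whether nets of size $\Omega(\frac1\eps\log\frac1\eps)$ can be necessary. Very recently Cao, Xiao and Zhao~\cite{CXZ26} proved a lower bound of $\Omega(\frac1\eps\log\log\frac1\eps)$, and the logarithmic bound for the dual set system. They allow different radii, and they leave the primal question open. On the algorithmic side, Chan and Grant~\cite{CG14} proved APX-hardness for unit balls in $\R^3$, for halfspaces in $\R^4$, and for covering points by axis-parallel rectangles. Elbassioni, Gajjala and Ray~\cite{EGR26} used the Unique Games theorem to exclude every constant factor for hitting boxes in $\R^3$ and halfspaces in $\R^6$.

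We prove the following results, in which all implied constants are absolute.
\begin{itemize}
\item Translates of a union of $k\ge2$ tetrahedra have nets of size $O(\frac{k\log k}\eps)$ (Theorem~\ref{thm:upper}). This is tight for every $k$ and all sufficiently small $\eps$ (Theorem~\ref{thm:tower}). Convex polytopes with $k$ vertices can require $\Omega(\frac k\eps)$ points (Theorem~\ref{thm:convex}).
\item Unit balls in $\R^3$ can require nets of size $\Omega(\frac1\eps\log\frac1\eps)$ (Theorem~\ref{thm:balls}). This settles the question of~\cite{MV17,CXZ26}, already for congruent balls.
\item Hitting set and set cover for unit balls in $\R^3$ are NP-hard to approximate within any constant. Under a stronger assumption they are hard within $(\log n)^c$. The same holds for halfspaces in $\R^4$ and for covering by rectangles. For unions of $k$ tetrahedra, a factor $O(k\log k)$ is achievable and a factor $\Omega(k)$ is NP-hard (Theorems~\ref{thm:alg}, \ref{thm:hard} and~\ref{thm:cover}).
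\end{itemize}

The upper bound combines known ideas, which we credit where they are used. There are two main new steps. The first is an exact representation, by unit balls, of the incidences between the arcs and the paths of a butterfly network. This is the incidence structure behind the rectangles of Pach and Tardos. The second is a reduction that encodes an arbitrary hypergraph in a butterfly and loses only a constant factor. It does not use Unique Games.

\section{Small Epsilon-Nets for Polytopes in $\R^3$}

In this section $T$ is a union of $k\ge2$ tetrahedra, which may overlap. For example, a convex polytope with $k$ vertices is a union of at most $2k$ tetrahedra. We allow $P$ to be a multiset and count points with multiplicity. Instead of building one net for each tetrahedron, we collect a few large subsets of $P$ for each of them and then hit all these subsets together.

\subsection{From Polytopes to Octants}

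An \emph{octant} with apex $a$ is the set $(-\infty,a_1]\times(-\infty,a_2]\times(-\infty,a_3]$. A \emph{cone} is an image of an octant under an invertible affine map. The first lemma is the grid argument of~\cite{L08}, with a separate grid for each tetrahedron.

\begin{lemma}\label{lem:grid}
There are $4k$ pairs $(\mathcal G,C)$, each consisting of a partition $\mathcal G$ of $\R^3$ and a cone $C$, with the following property. Suppose a translate $T'$ of $T$ contains at least $\eps n$ points of $P$. Then for one of the pairs there are a cell $Q\in\mathcal G$ and a translate $C'$ of $C$ with
\[
Q\cap C'\subseteq T'\qquad\text{and}\qquad |Q\cap C'\cap P|\ge \frac{\eps n}{125k}.
\]
\end{lemma}

\begin{proof}
For each tetrahedron choose affine coordinates in which it is $\{x,y,z\ge0,\ x+y+z\le1\}$. Let $\mathcal G$ be the grid of half-open cubes of side $1/4$ in these coordinates, and pair it with each of the four vertex cones.

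A cell that meets the planes $x=a$, $y=b$ and $z=c$ misses the plane $x+y+z=a+b+c+1$. So no cell meets all four facet planes of a translate of the tetrahedron. On any cell that it meets, the translate therefore coincides with one of its vertex cones. It meets at most $5^3$ cells, and the pigeonhole principle finishes the proof.
\end{proof}

\subsection{Small Epsilon-Nets for Many Families of Octants}

The next lemma gives what Mustafa and Ray~\cite{MR17} call an Mnet. We include a direct proof, which follows the packing idea of Pyrga and Ray~\cite{PR08}.

\begin{lemma}\label{lem:mnet}
Let $m$ be a positive multiple of $24$ and let $c_0=4\cdot24^3$. For any $n$ points in $\R^3$ one can compute in polynomial time at most $c_0n/m$ subsets, each of size at least $m/8$, such that every octant with at least $m$ points contains one of them.
\end{lemma}

\begin{proof}
Replace the coordinates by their ranks, breaking ties arbitrarily. Every subset that was cut out by an octant is still cut out by one. Moreover, every octant with at least $m$ points now contains an octant with exactly $m$ points. Greedily choose a maximal family $\mathcal O$ of octants with exactly $m$ points, any two of which share at most $m/4$ points.

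Fix $O\in\mathcal O$ and a coordinate $j$. Consider the other members of $\mathcal O$ whose apex is at least as large as the apex of $O$ in both coordinates other than $j$. Their intersections with $O$ are nested, so together they cover at most $m/4$ points of $O$. Delete these points from $O$, for $j=1,2,3$. At least $m/4$ points remain. Of any two apexes, one is at least as large as the other in two coordinates, so the remaining sets are pairwise disjoint. Hence $|\mathcal O|\le4n/m$.

For each $O\in\mathcal O$ and each $j$, sort the points of $O$ by coordinate $j$ and cut them into $24$ consecutive groups of equal size. Output every set $A_1\cap A_2\cap A_3$ of size at least $m/8$, where $A_j$ is a union of initial groups in order $j$. There are at most $24^3$ such sets for each $O$.

By maximality, an octant $O'$ with exactly $m$ points shares more than $m/4$ points with some $O\in\mathcal O$. The shared points form the intersection of three initial segments of the points of $O$. Rounding each segment down to whole groups loses at most $3m/24=m/8$ points in total. So $O'$ contains an output set.
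\end{proof}

Together the two lemmas give the upper bound.

\begin{theorem}\label{thm:upper}
Let $T\subseteq\R^3$ be a union of $k\ge2$ tetrahedra. Every finite multiset $P\subseteq\R^3$ has an $\eps$-net of size $O(\frac{k\log k}{\eps})$ for the translates of $T$. Given the tetrahedra, it can be computed deterministically in time polynomial in the input size and $1/\eps$.
\end{theorem}

\begin{proof}
Put $\delta=\eps/(125k)$. After repeating all points equally often we may assume $\delta n\ge24$. Choose a multiple $m$ of $24$ with $\delta n/2\le m\le\delta n$. For every pair $(\mathcal G,C)$ of Lemma~\ref{lem:grid}, apply Lemma~\ref{lem:mnet} to the points of each cell, in coordinates in which $C$ is an octant. This gives at most $4kc_0n/m$ sets of size at least $m/8$. Any set of points that hits all of them is an $\eps$-net.

At any time, some point lies in at least an $m/(8n)$ fraction of the sets not yet hit. After $\lceil(8n/m)\ln k\rceil$ greedy choices, at most $4c_0n/m$ sets are left, and we take one point from each. Since $n/m\le250k/\eps$, the bound follows.
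\end{proof}

\section{Large Epsilon-Nets for Unit Balls and Polytopes in $\R^3$}

\subsection{From Butterflies to Unit Balls and Towers}

\begin{definition}
Let $N\ge2$ and $d\ge1$. The \emph{butterfly} $\mathcal B(N,d)$ is a directed graph with layers $0,\dots,d$. The nodes of each layer are the words in $\{0,\dots,N-1\}^d$. An \emph{arc of level $i$} leads from a word in layer $i-1$, its tail, to a word in layer $i$, its head, whenever the two words agree outside position $i$. Fixing the letters outside position $i$ gives a \emph{block} of level $i$, which is a complete bipartite graph with $N$ tails and $N$ heads. A \emph{path} always runs from layer $0$ to layer $d$.
\end{definition}

Each level has $N^{d-1}$ blocks and $N^{d+1}$ arcs. There is exactly one path from a word $b$ to a word $a$, and its arc of level $i$ is described by
\[
(a_1,\dots,a_i;\ b_i,\dots,b_d).
\]
If we choose a perfect matching in every block, the chosen arcs split into $N^d$ paths.

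We now represent the paths by unit balls and the arcs by points. The centers will lie on the cylinder of radius $1$ around the $z$-axis, and the points very close to the axis. The part of the cylinder within distance $1$ of such a point is a flat oval. The heights of the centers form a Cantor-like set, so the upper tip of an oval can cut an interval out of one cluster of centers and miss all other clusters. Cantor-like spacing is also used in~\cite{CXZ26}, with different embeddings.

\begin{lemma}\label{lem:ball}
There are points $p_\rho\in\R^3$ for the arcs $\rho$ of $\mathcal B(N,d)$ and points $c_\pi\in\R^3$ for its paths $\pi$ such that $|p_\rho-c_\pi|<1$ if $\rho$ lies on $\pi$, and $|p_\rho-c_\pi|>1$ otherwise. Each point is rational and can be computed in time polynomial in $d$ and $\log N$.
\end{lemma}

\begin{proof}
Put $X=N^d$, $\sigma=1/(30NX^2)$ and $h_j=\sigma^{2(d-j)}$. Then
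\begin{equation}\label{eq:tail}
(N-1)\sum_{l<j}h_l\le N\sigma^2h_j .
\end{equation}
For the path $\pi$ from $b$ to $a$ let
\[
\xi=\frac1{2X}+\sum_{j=1}^d a_jN^{-j},\qquad
u=\frac{(1-\xi^2,\ 2\xi)}{1+\xi^2},\qquad
t=\sum_{j=1}^d b_jh_j,\qquad c_\pi=(u,t).
\]
For the arc $\rho=(a'_1,\dots,a'_i;b'_i,\dots,b'_d)$ let $\alpha=\sum_{j\le i}a'_jN^{-j}$, $\beta=\alpha+N^{-i}$, and
\[
w=\frac{(1-\alpha\beta,\ \alpha+\beta)}{1+\alpha\beta},\qquad
t_0=\sum_{j\ge i}b'_jh_j,\qquad s=\sigma h_i,\qquad
p_\rho=\Bigl(\frac{s^2}2\,w,\ t_0-s\Bigr).
\]
The numbers $\alpha,\beta,\xi$ lie in $[0,1]$. Direct computation gives $|u|=1$, $|w|^2=1+(\frac{\beta-\alpha}{1+\alpha\beta})^2\le2$, and
\begin{align}
\langle w,u\rangle-1&=\frac{2(\xi-\alpha)(\beta-\xi)}{(1+\alpha\beta)(1+\xi^2)},\label{eq:chord}\\
\frac{|p_\rho-c_\pi|^2-1}{s^2}&=\Bigl(1+\frac{t-t_0}s\Bigr)^2+\frac{s^2|w|^2}4-\langle w,u\rangle.\label{eq:dist}
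\end{align}
The number $\xi$ has distance at least $1/(2X)$ from both $\alpha$ and $\beta$, so \eqref{eq:chord} has absolute value at least $1/(8X^2)$. It is positive exactly when $\alpha<\xi<\beta$, that is, when $a_j=a'_j$ for all $j\le i$.

Suppose first that $b_j\ne b'_j$ for some $j\ge i$, and take the largest such $j$. By~\eqref{eq:tail} we have $|t-t_0|\ge h_j/2\ge s/(2\sigma)\ge15s$. The first term on the right of~\eqref{eq:dist} is then at least $14^2$, so \eqref{eq:dist} is positive.

Now suppose that $b_j=b'_j$ for all $j\ge i$. By~\eqref{eq:tail} we have $0\le(t-t_0)/s\le N\sigma$. The first two terms on the right of~\eqref{eq:dist} add up to a number between $1$ and $1+3N\sigma=1+1/(10X^2)$. So \eqref{eq:dist} is nonzero and its sign is opposite to that of~\eqref{eq:chord}. It is therefore negative exactly when $\rho$ lies on $\pi$.
\end{proof}

A polytope made of $d$ boxes can do the same. For the path $\pi$ from $b$ to $a$, and for $1\le i\le d$, put
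\[
f(\pi)=\Bigl(\sum_j a_j(2N)^{d-j},\ \sum_j b_j(2N)^{j-1}\Bigr),\qquad
R_i=\Bigl\{(x,y):|x|\le\tfrac{(2N)^{d-i}}2,\ |y|\le\tfrac{(2N)^{i-1}}2\Bigr\}.
\]
The \emph{tower} $T(N,d)=\bigcup_{i=1}^d R_i\times[i-\frac12,i+\frac12]$ is a connected polytope and a union of $5d$ tetrahedra.

\begin{lemma}\label{lem:tower}
For paths $\pi,\pi'$ and integers $j,i$, the point $(f(\pi'),j+i)$ lies in $T(N,d)+(f(\pi),j)$ if and only if $1\le i\le d$ and the two paths share their arc of level $i$. The point never lies on the boundary.
\end{lemma}

\begin{proof}
We have $(N-1)\sum_{0\le l<e}(2N)^l<(2N)^e/2$. So two integers whose digits in base $2N$ are less than $N$ differ by less than $(2N)^e/2$ if they agree in all digits of weight at least $(2N)^e$. Otherwise they differ by more than $(2N)^e/2$. Apply this to the first coordinate with $e=d-i$ and to the second with $e=i-1$.
\end{proof}

\subsection{Large Epsilon-Nets for Unit Balls}

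With Lemma~\ref{lem:ball} we can use the set system of Pach and Tardos~\cite{PT13}. The proof below contains a short version of their argument.

\begin{theorem}\label{thm:balls}
For every $0<\eps\le1/4$ there is a finite set $P\subseteq\R^3$ for which every $\eps$-net for unit balls has more than $(\lfloor\log_2\frac1\eps\rfloor-1)/(16\eps)$ points. Hence the worst-case size of a smallest $\eps$-net is $\Theta(\frac1\eps\log\frac1\eps)$, both for unit balls and for arbitrary balls in $\R^3$.
\end{theorem}

\begin{proof}
Let $N=2$ and $d=\lfloor\log_2\frac1\eps\rfloor-1$. Call an arc \emph{straight} if its tail and head are the same word. Let $P$ consist of the points $p_\rho$ of the $d2^d$ straight arcs, and let $S\subseteq P$ with $|S|\le|P|/4$.

In each block choose the two straight arcs if neither belongs to $S$, and the other two arcs otherwise. The resulting $2^d$ paths avoid $S$ and contain at least $|P|-2|S|\ge|P|/2$ straight arcs in total. One of them, $\pi$, contains at least $2^{-d-1}|P|\ge\eps|P|$ straight arcs. The unit ball around $c_\pi$ shows that $S$ is not an $\eps$-net. So every $\eps$-net has more than $d2^d/4\ge d/(16\eps)$ points. The matching upper bound is from~\cite{HW87}.
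\end{proof}

\subsection{Large Epsilon-Nets for Polytopes}

The same argument for towers gives only $\Omega(k/\eps)$. To gain the factor $\log k$ we let each box of the tower contain about $\log k$ points, and we use the same points for all $d$ boxes. We first record the usual way of passing to smaller $\eps$.

\begin{lemma}\label{lem:copies}
Let $T$ be bounded. Suppose that for every $S\subseteq P$ with $|S|\le\delta|P|$, some translate of $T$ contains at least $g$ points of $P$ and none of $S$. Then for every $\eps\le g/|P|$ there is a point set whose $\eps$-nets for translates of $T$ all have size at least $\delta g/(2\eps)$.
\end{lemma}

\begin{proof}
Take $\lfloor g/(\eps|P|)\rfloor$ copies of $P$ that are far apart. An $\eps$-net must contain more than $\delta|P|$ points of each copy.
\end{proof}

Let $d$ be large and put $r=\lfloor\frac13\log_2d\rfloor$, so that $d\ge256\,r4^r$. Let $D$ be a multiple of $4$ that is large in terms of $d$, and put $N=4D$ and $B=N^{d-1}$. Call an arc of level $i$ \emph{short} if $(a_i-b_i)\bmod N$ lies in $\{0,\dots,D-1\}$. In a block, every tail and every head is incident to exactly $D$ short arcs.

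Place $rD$ \emph{particles} on each node of layer $0$, and let $P_0$ be the set of all particles. For $i=1,\dots,d$, each node of layer $i-1$ distributes its particles among its $D$ outgoing short arcs, $r$ to each arc. It does so uniformly at random and independently of the other nodes. Each node of layer $i$ then holds $rD$ particles again. In the end every particle has traced a path, every short arc has carried $r$ particles, and the other arcs have carried none.

Given $S\subseteq P_0$, call a short arc \emph{free} if it carries no particle of $S$. Call a block \emph{good} if it contains a matching of $D/2$ free arcs. The next proof exposes one level at a time and then takes a union bound over $S$, a scheme taken from~\cite{CPST09,PT13}.

\begin{lemma}\label{lem:good}
There is an outcome in which, for every $S\subseteq P_0$ with $|S|\le|P_0|/4$, at least $dB/5$ of the $dB$ blocks are good.
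\end{lemma}

\begin{proof}
Fix $S$. A node is \emph{rich} if at least half of its particles are outside $S$. A block is \emph{promising} if at least $D$ of its $4D$ tails are rich. In each layer at most half of the nodes are not rich. Hence at least a third of the blocks of each level are promising.

Consider a promising block, and condition on all earlier levels and on the other blocks of its level. Process $D$ of its rich tails in turn, building a matching of free arcs, and stop when it has $D/2$ arcs. For the current tail, choose $D/4$ short arcs that lead to unmatched heads, and reveal their particles one by one. Only a quarter of the particles of this tail are revealed, so each is outside $S$ with conditional probability at least $1/4$. Thus the probability that none of the chosen arcs is free is at most $\exp(-4^{-r}D/4)$. If the block is not good, this must happen for at least $D/2$ of the $D$ tails. The probability of that is at most
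\[
p=2^D\exp(-4^{-r}D^2/8)<1 .
\]

So with probability at most $2^{dB}p^{dB/8}$ there are $dB/8$ or more blocks that are promising but not good. There are at most $2^{|P_0|}=2^{4rD^2B}$ sets $S$. The natural logarithm of the product of these two numbers is
\[
B\Bigl[\Bigl(4r\ln2-\frac{d\,4^{-r}}{64}\Bigr)D^2+\frac{dD\ln2}{8}+d\ln2\Bigr].
\]
The coefficient of $D^2$ is negative, so the whole expression is negative for large $D$. Hence in some outcome every $S$ has at least $(\frac13-\frac18)dB\ge dB/5$ good blocks.
\end{proof}

We can now show that Theorem~\ref{thm:upper} is optimal.

\begin{theorem}\label{thm:tower}
For every $k\ge2$ there is a polytope $T\subseteq\R^3$, a union of at most $k$ tetrahedra, with the following property. For all sufficiently small $\eps$ there is a point set whose $\eps$-nets for translates of $T$ all have size $\Omega(\frac{k\log k}\eps)$.
\end{theorem}

\begin{proof}
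For bounded $k$ the trivial bound $\Omega(1/\eps)$ suffices. Otherwise let $d=\lfloor k/5\rfloor$ and $T=T(N,d)$, and fix the outcome of Lemma~\ref{lem:good}. For each particle, with path $\pi'$, and each height $l\in\{1,\dots,3d\}$, put a point at $(f(\pi'),l)$. This defines $P$. By Lemma~\ref{lem:tower}, coinciding points can be moved slightly apart without affecting the argument.

Let $S\subseteq P$ with $|S|\le|P|/24=d|P_0|/8$, and let $S_l\subseteq P_0$ be its part at height $l$. At least $d/2$ of the heights $l\in\{d+1,\dots,2d\}$ satisfy $|S_l|\le|P_0|/4$. So there are at least $d^2B/10$ pairs consisting of such a height $l$ and a block that is good for $S_l$. Assign to each pair the number $j=l-i\in\{1,\dots,2d\}$, where $i$ is the level of the block. Fix a value $j$ that is assigned at least $dB/20$ times.

In each block of level $i$ that is good for $S_{j+i}$, take a matching of $D/2$ arcs that are free for $S_{j+i}$. In all other blocks take the empty matching. Each block has $N'\ge2D$ unmatched nodes on either side. The arcs between them that are not short form a bipartite graph of minimum degree at least $N'-D\ge N'/2$. By Hall's theorem, such arcs complete the matching to a perfect one.

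We obtain $N^d=4DB$ paths that together contain at least $dBD/40$ of the chosen free arcs and no other short arc. One of them, $\pi$, contains at least $d/160$ free arcs. By Lemma~\ref{lem:tower}, the translate $T+(f(\pi),j)$ contains at least $dr/160$ points of $P$ and none of $S$. Now apply Lemma~\ref{lem:copies} with $\delta=1/24$ and $g=dr/160$.
\end{proof}

\subsection{Large Epsilon-Nets for Convex Polytopes}

Towers are not convex. For convex polytopes we replace the butterfly by the grid $[m]^d$, where $[m]=\{1,\dots,m\}$. A \emph{line of direction $i$} is obtained by fixing all coordinates except the $i$th.

\begin{lemma}\label{lem:convex}
For all $d\ge3$ and $m\ge2$ there are a convex polytope $T\subseteq\R^3$ with at most $2d$ vertices, a point $p_\ell$ for each line $\ell$, and a translate $T_z$ for each $z\in[m]^d$, such that $p_\ell\in T_z$ if and only if $z\in\ell$.
\end{lemma}

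\begin{proof}
Let $K$ be large in terms of $d$ and $m$, and let $L$ be large in terms of $d$, $m$ and $K$. Put
\[
c_i=(0,i,i^2),\qquad u_i=(K^i,K^{2i},2iK^{2i}),\qquad T=\conv\{Lc_i\pm mu_i:1\le i\le d\}.
\]
Let $v=\sum_jn_ju_j$ with integers $|n_j|\le m$. We claim that $Lc_i+v\in T$ if and only if $n_j=0$ for all $j\ne i$. The lemma then holds with $T_z=T+\sum_jz_ju_j$ and $p_\ell=Lc_i+\sum_{j\ne i}\ell_ju_j$, where $i$ is the direction of $\ell$ and the $\ell_j$ are its fixed coordinates.

The ``if'' part of the claim is clear. For the converse, let $j$ be the largest index other than $i$ with $n_j\ne0$. It suffices to find a linear function $\varphi$, independent of $L$, with
\[
\varphi(c_l)<\varphi(c_i)\ \text{ for all } l\ne i,\qquad \varphi(v)>m|\varphi(u_i)|.
\]
Indeed, for large $L$ the maximum of $\varphi$ on $T$ is then $L\varphi(c_i)+m|\varphi(u_i)|$, and there are only finitely many pairs $(i,v)$.

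If $j>i$, the first coordinate of $v$ has absolute value at least $K^j/2>mK^i$. Take $\varphi(x)=\pm x_1+\theta(2ix_2-x_3)$, with the sign of that coordinate and with $\theta>0$ small. Then $\varphi(c_l)-\varphi(c_i)=-\theta(l-i)^2$, $|\varphi(u_i)|=K^i$ and $\varphi(v)>mK^i$.

If $j<i$, take $\varphi(x)=2ix_2-x_3\pm\frac12(x_2-K^ix_1)$. For either sign we have $\varphi(u_i)=0$, and $\varphi(c_l)-\varphi(c_i)=-(l-i)^2\pm\frac12(l-i)<0$ for $l\ne i$. Moreover $\varphi(v)=\mp\frac12n_jK^{i+j}+O_{d,m}(K^{i+j-1})$, which is positive for one of the two signs.
\end{proof}

\begin{theorem}\label{thm:convex}
For every $k\ge6$ there is a convex polytope $T\subseteq\R^3$ with at most $k$ vertices such that, for all sufficiently small $\eps$, some point set requires $\eps$-nets of size $\Omega(k/\eps)$ for translates of $T$.
\end{theorem}

\begin{proof}
Let $d=\lfloor k/2\rfloor$ and $\theta=4^{-d}/30$. Identify the lines of direction $i$ with $[m]^{d-1}$. As in~\cite{BNS92}, a \emph{cylinder intersection} is a set of such lines of the form $\bigcap_{j\ne i}C_j$, where membership in $C_j$ does not depend on coordinate $j$. Over all directions there are at most $d\,2^{(d-1)m^{d-2}}$ of them. Put each line into a set $A$ independently with probability $1/2$. By Hoeffding's inequality, a given cylinder intersection $C$ violates
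\begin{equation}\label{eq:cyl}
\bigl||A\cap C|-|C|/2\bigr|\le\theta m^{d-1}
\end{equation}
with probability at most $2\exp(-2\theta^2m^{d-1})$. For large $m$ we can therefore fix $A$ so that \eqref{eq:cyl} always holds.

Let $S\subseteq A$ with $|S|\le|A|/2$. Then $|A\setminus S|\ge dm^{d-1}/5$, so a grid point lies on at least $d/5$ lines of $A\setminus S$ on average. At least a tenth of the grid points thus lie on at least $d/10$ such lines. Hence there is a set $I$ of at least $d/10$ directions such that
\[
Z=\{z\in[m]^d:\text{for all $i\in I$, the line of direction $i$ through $z$ is in $A\setminus S$}\}
\]
has density at least $2^{-d}/10$.

For each $i\notin I$ in turn, delete from $Z$ the points whose line of direction $i$ is in $A$. Before this step, every slice $z_i=\text{const}$ of $Z$ is a cylinder intersection. By~\eqref{eq:cyl}, the step takes the density from $\mu$ to at least $\mu/2-\theta$. The final density is at least $4^{-d}/10-2\theta>0$. So some grid point lies on at least $d/10$ lines of $A$ and on none of $S$. Apply Lemmas~\ref{lem:convex} and~\ref{lem:copies} with $P=\{p_\ell:\ell\in A\}$, $\delta=1/2$ and $g=d/10$.
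\end{proof}

\section{From Epsilon-Nets to Hitting Sets}

We round the linear programming relaxation as in~\cite{ERS05}. Let $x:P\to\R_{\ge0}$ be an optimal fractional hitting set, of value $\tau^*\le\opt\le n$. Replace each point $p$ by $\lfloor2n\,x(p)\rfloor$ copies. There are at most $2n\tau^*$ copies, and every member of $\mathcal T$ contains at least $n$ of them. So an $\eps$-net with $\eps=1/(2\tau^*)$ is a hitting set, and Theorem~\ref{thm:upper} gives the following.

\begin{theorem}\label{thm:alg}
If $T\subseteq\R^3$ is given as a union of $k\ge2$ tetrahedra, the hitting set problem for translates of $T$ has a deterministic polynomial-time $O(k\log k)$-approximation.
\end{theorem}

\section{From Hypergraph Vertex Cover to Hitting Set}

Large nets limit what can be achieved by rounding the linear program. To exclude all efficient algorithms we need a reduction. We will label the arcs of a butterfly with the vertices of a hypergraph and keep the paths that spell out an edge.

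\subsection{Mixing Labelings}

Let $q$ be a prime and let $\Sigma=\{0,\dots,N-1\}$. A \emph{product set} is a set $X\times Y\subseteq\Sigma^2$.

\begin{definition}
Let $\Lambda\ge1$ be an integer and let $0<\eta\le1$. A labeling $\lambda:\Sigma^2\to\F_q$ is \emph{$(\Lambda,\eta)$-mixing} if, for every $v\in\F_q$ and every union $U$ of at most $\Lambda$ product sets,
\[
\bigl||U|-q\,|U\cap\lambda^{-1}(v)|\bigr|\le\eta N^2 .
\]
\end{definition}

\begin{lemma}\label{lem:mix}
\begin{enumerate}
\item If $N=q^t\ge(2^\Lambda q/\eta)^2$ and $\Sigma$ is identified with $\F_q^t$, then the inner product is $(\Lambda,\eta)$-mixing.
\item If $N\ge2\Lambda q^2/\eta^2$, then a uniformly random labeling is $(\Lambda,\eta)$-mixing with probability at least $9/10$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\chi$ be a nontrivial additive character of $\F_q$. The matrix $(\chi(\langle b,a\rangle))_{b,a}$ has orthogonal rows of length $\sqrt N$. So its sum over a product set has absolute value at most $N^{3/2}$; this is Lindsey's lemma. Since $q\cdot\mathbf 1[x=v]-1=\sum_{\chi\ne1}\chi(x-v)$, the error for one product set is at most $qN^{3/2}$. Intersections of product sets are product sets. By inclusion--exclusion, the error for $U$ is at most $2^\Lambda qN^{3/2}\le\eta N^2$.

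(2) By Hoeffding's inequality, a fixed pair $(v,U)$ fails with probability at most $2\exp(-2\eta^2N^2/q^2)\le2e^{-4\Lambda N}$. There are at most $q4^{\Lambda N}$ pairs, and $2qe^{-2\Lambda N}<1/10$.
\end{proof}

\subsection{From Hypergraphs to Butterflies}

Let $H=(V,E)$ be a hypergraph with at least one edge. Assume that its edges have between $1$ and $\kappa$ vertices and that its maximum degree is $\Delta$. Write $\tau(H)$ for the size of a smallest vertex cover, and put $d=2\kappa$. Choose a prime $q$ with $|V|<q\le2|V|$, and identify $V$ with a subset of $\F_q\setminus\{0\}$.

A \emph{pattern} of an edge $e$ is a sequence $\omega\in\F_q^d$ in which every vertex of $e$ occurs once and all other entries are $0$. Let $W$ be the set of all patterns of all edges, so $|W|\le|E|d^\kappa$. Put
\[
\Lambda=\Delta d^\kappa,\qquad \eta=\frac1{2d(|V|+|W|)} .
\]
Every vertex occurs in at most $\Lambda$ patterns.

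Given a labeling $\lambda:\Sigma^2\to\F_q$, give the arc $(a_1,\dots,a_i;b_i,\dots,b_d)$ of $\mathcal B(N,d)$ the label $\lambda(b_i,a_i)$. We define a hitting set instance $H^\lambda$. Its elements are the arcs with a label in $V$. It has one range for each path whose label sequence is a pattern, namely the set of elements on that path.

\begin{lemma}\label{lem:red}
If $\lambda$ is $(\Lambda,\eta)$-mixing and $M=dN^{d+1}/q$, then
\[
\tfrac14M\,\tau(H)\le\opt(H^\lambda)\le2M\,\tau(H).
\]
\end{lemma}

\begin{proof}
The mixing property for $U=\Sigma^2$ shows that each label occurs on at most $2M$ arcs. The arcs whose labels lie in a vertex cover of $H$ hit every range. This proves the upper bound.

For the lower bound, let $S$ be a hitting set and let $S_v$ be the set of its arcs with label $v$. We first enlarge each $S_v$ to a set $U_v$ of arcs with arbitrary labels, in the spirit of the dense model theorem~\cite{RTTV08}. Then we read off a vertex cover from a random path.

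For a pattern $\omega$, call a node of layer $i$ \emph{$\omega$-reachable} if it can be reached from layer $0$ along arcs outside $S$ with labels $\omega_1,\dots,\omega_i$. Call an arc \emph{$\omega$-critical} if its tail is $\omega$-reachable and its head is not, whatever its own label is. Three facts follow.
\begin{enumerate}
\item[(a)] Every path contains an $\omega$-critical arc. Indeed, all nodes of layer $0$ are $\omega$-reachable, and no node of layer $d$ is, because $S$ is a hitting set.
\item[(b)] An $\omega$-critical arc of level $i$ with label $\omega_i$ belongs to $S$.
\item[(c)] Within a block, the $\omega$-critical arcs form a product set.
\end{enumerate}

For $v\in V$, let $U_v$ consist, for each level $i$, of the arcs of that level that are $\omega$-critical for some pattern with $\omega_i=v$. Within a block, $U_v$ is a union of at most $\Lambda$ product sets by (c). Its arcs with label $v$ lie in $S_v$ by (b). Summing the mixing inequality over all blocks gives
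\begin{equation}\label{eq:Uv}
|U_v|\le q|S_v|+\eta dN^{d+1}.
\end{equation}
For $\omega\in W$, let $U'_\omega$ consist of the $\omega$-critical arcs on the levels $i$ with $\omega_i=0$. No arc of $S$ has label $0$, so by (b) no arc of $U'_\omega$ has label $0$. The mixing inequality now gives
\begin{equation}\label{eq:Uw}
|U'_\omega|\le\eta dN^{d+1}.
\end{equation}

Let $\pi$ be any path of the butterfly, with arbitrary labels. Define
\[
C(\pi)=\{v\in V:\pi\text{ has more than $\kappa$ arcs in }U_v\},\qquad
F(\pi)=\{\omega\in W:\pi\text{ has an arc in }U'_\omega\}.
\]
Suppose an edge $e$ is disjoint from $C(\pi)$. For every $v\in e$ there are at least $d-\kappa=\kappa$ levels on which the arc of $\pi$ is not in $U_v$. We can greedily assign distinct such levels to the vertices of $e$, and this defines a pattern $\omega$ of $e$. By (a), $\pi$ has an $\omega$-critical arc, say of level $i$. If $\omega_i$ were a vertex $v$, this arc would lie in $U_v$, contrary to the choice of levels. So $\omega_i=0$ and $\omega\in F(\pi)$.

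Distinct edges have distinct patterns, so $C(\pi)$ misses at most $|F(\pi)|$ edges. Therefore $\tau(H)\le|C(\pi)|+|F(\pi)|$ for every $\pi$. A uniformly random path contains a given arc with probability $N^{-d-1}$. Taking expectations and using \eqref{eq:Uv} and \eqref{eq:Uw}, we obtain
\[
\tau(H)\le\frac1\kappa\Bigl(\frac{q|S|}{N^{d+1}}+\eta d|V|\Bigr)+\eta d|W|\le\frac{2|S|}M+\frac12 .
\]
Since $\tau(H)\ge1$, this gives $|S|\ge M\tau(H)/4$.
\end{proof}

By Lemma~\ref{lem:ball}, $H^\lambda$ is a hitting set instance for unit balls. By Lemma~\ref{lem:tower}, it is also one for translates of $T(N,d)$. For this, represent an arc of level $i$ by $(f(\pi'),i)$, where $\pi'$ is any path through it, and represent a path $\pi$ by $T(N,d)+(f(\pi),0)$. Both instances can be written down in time polynomial in $N^d$ and the size of $H$.

\subsection{Hardness of Approximation}

We use two published results.
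\begin{enumerate}
\item[(A)] For every $\kappa\ge3$ and $\delta>0$ there is a $\Delta$ such that, for $\kappa$-uniform hypergraphs of maximum degree at most $\Delta$, it is NP-hard to distinguish $\tau(H)\le\frac{1+\delta}{\kappa-1}|V|$ from $\tau(H)\ge(1-\delta)|V|$. This is due to Dinur, Guruswami, Khot and Regev~\cite{DGKR05}; see~\cite[Section~2]{GL17} for the degree bound.
\item[(B)] A \emph{projection game} is a bipartite graph with an alphabet for each side and, for each edge $uw$, a map $g_{uw}$ from the left alphabet to the right one. Its value is the largest fraction of edges with $g_{uw}(x_u)=x_w$ under an assignment $x$ of letters. There is a $\gamma>0$ such that, for every $\ell$, a 3SAT formula of size $s$ can be turned in time $s^{O(\ell)}$ into a biregular projection game with alphabets of size at most $7^\ell$. The value is $1$ if the formula is satisfiable and at most $2^{-\gamma\ell}$ otherwise. This is the PCP theorem with parallel repetition~\cite{R98}; see~\cite{F98}.
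\end{enumerate}

\begin{theorem}\label{thm:hard}
There is an absolute constant $c>0$ for which the following hold.
\begin{enumerate}
\item The hitting set problem for unit balls in $\R^3$ is NP-hard to approximate within any constant factor.
\item Unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(2^{\mathrm{polylog}\,n})$, it has no polynomial-time $(\log n)^c$-approximation, where $n$ is the number of points and balls.
\item For every sufficiently large fixed $k$, the hitting set problem for translates of a union $T$ of $k$ tetrahedra, with $T$ part of the input, is NP-hard to approximate within $ck$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1) and (3), take $H$ from (A) with $\delta=1/3$, so that the gap is $(\kappa-1)/2$. Here $d$ and $\Lambda$ are constants. Lemma~\ref{lem:mix}(1) gives an explicit mixing labeling with $N$ polynomial in the size of $H$. So the reduction is deterministic and runs in polynomial time. By Lemma~\ref{lem:red}, the gap for $H^\lambda$ is at least $(\kappa-1)/16$. Since $\kappa$ is arbitrary, (1) follows. Since $T(N,d)$ is a union of $10\kappa$ tetrahedra, so does (3).

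For (2) we apply a standard form of the reduction of Lund and Yannakakis~\cite{LY94} to the game in (B), with $\ell=\lceil\log_7\log_2s\rceil$. By duplicating vertices, which does not change the value, we may assume that both sides have the same size. The graph is then regular; let $t$ be its number of vertices. The vertices of $H$ are the pairs of a game vertex and a letter of its alphabet. For every game edge $uw$ and every subset $J$ of the right alphabet, $H$ has the edge
\[
\{(u,\alpha):g_{uw}(\alpha)\in J\}\cup\{(w,\beta):\beta\notin J\}.
\]
An assignment that satisfies all game edges gives a vertex cover of size $t$.

Conversely, take a vertex cover of size $\mu t$, and let $A_u$ be the set of letters it selects at $u$. The choice $J=A_w$ shows that $g_{uw}(A_u)$ meets $A_w$ for every game edge. At least half of the game edges satisfy $|A_u|+|A_w|\le4\mu$. Choosing a random letter from each nonempty $A_u$ therefore shows that the value is at least $1/(8\mu^2)$. For unsatisfiable formulas this gives $\tau(H)\ge t(\log_2s)^{\gamma'}/3$, with an absolute constant $\gamma'>0$.

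This hypergraph has $\kappa=O(\log s)$, and $|V|$, $|W|$, $\Lambda$ and $1/\eta$ are all at most $s^{O(\log\log s)}$. We use a random labeling, for which Lemma~\ref{lem:mix}(2) allows $N=s^{O(\log\log s)}$. The instance $H^\lambda$ then has size $n\le N^{O(d)}\le2^{(\log_2s)^3}$ for large $s$. With probability at least $9/10$, Lemma~\ref{lem:red} applies and gives a gap of $(\log_2s)^{\gamma'}/24$. For $c<\gamma'/3$, a $(\log n)^c$-approximation would thus decide 3SAT in randomized quasi-polynomial time.
\end{proof}

\section{From Hitting Set to Set Cover}

We have $p\in T+x$ if and only if $x\in(-T)+p$. As observed in~\cite{L08}, exchanging points and translation vectors therefore turns hitting set for translates of $T$ into set cover for translates of $-T$, and conversely. The reflection preserves unit balls and the number of tetrahedra.

Two further families come for free. The lifting $p\mapsto(p,|p|^2)$ turns balls in $\R^3$ into halfspaces in $\R^4$. Also, by Lemma~\ref{lem:tower}, $H^\lambda$ is the problem of covering points $f(\pi)$ in the plane by rectangles $R_i+f(\pi')$, one for each element of $H^\lambda$. We arrive at our last result.

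\begin{theorem}\label{thm:cover}
Theorems~\ref{thm:alg} and~\ref{thm:hard} also hold for the set cover problem. Parts (1) and (2) of Theorem~\ref{thm:hard} also hold for hitting set and set cover with halfspaces in $\R^4$, and for set cover with axis-parallel rectangles in $\R^2$.
\end{theorem}

\section{Conclusions and Open Problems}

For small $\eps$, the worst-case size of epsilon-nets for translates of a union of $k$ tetrahedra is $\Theta(\frac{k\log k}\eps)$. For unit balls in $\R^3$ it is $\Theta(\frac1\eps\log\frac1\eps)$, and no constant-factor approximation for hitting set or set cover exists unless $\mathrm P=\mathrm{NP}$.

Three gaps remain. For convex polytopes with $k$ vertices, our net bounds are $\Omega(\frac k\eps)$ and $O(\frac{k\log k}\eps)$. For unions of $k$ tetrahedra, the best approximation factor lies between $\Omega(k)$ and $O(k\log k)$ if $\mathrm P\ne\mathrm{NP}$. For unit balls, we do not know whether the hardness factor $(\log n)^c$ can be raised to $\Omega(\log n)$.

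\begin{thebibliography}{99}

\bibitem{BNS92}
L.~Babai, N.~Nisan, and M.~Szegedy.
Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs.
\emph{J. Comput. Syst. Sci.}, 45(2):204--232, 1992.

\bibitem{BG95}
H.~Br\"onnimann and M.~T. Goodrich.
Almost optimal set covers in finite VC-dimension.
\emph{Discrete Comput. Geom.}, 14:463--479, 1995.

\bibitem{CXZ26}
X.~Cao, W.~Xiao, and W.~Zhao.
Superlinear strong $\eps$-nets for three-dimensional Euclidean balls and axis-parallel ellipses.
arXiv:2612.15139, 2026.

\bibitem{CG14}
T.~M. Chan and E.~Grant.
Exact algorithms and APX-hardness results for geometric packing and covering problems.
\emph{Comput. Geom.}, 47(2):112--124, 2014.

\bibitem{CPST09}
X.~Chen, J.~Pach, M.~Szegedy, and G.~Tardos.
Delaunay graphs of point sets in the plane with respect to axis-parallel rectangles.
\emph{Random Structures Algorithms}, 34(1):11--23, 2009.

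\bibitem{DGKR05}
I.~Dinur, V.~Guruswami, S.~Khot, and O.~Regev.
A new multilayered PCP and the hardness of hypergraph vertex cover.
\emph{SIAM J. Comput.}, 34(5):1129--1146, 2005.

\bibitem{EGR26}
K.~Elbassioni, R.~Gajjala, and S.~Ray.
Tight approximation thresholds for geometric stabbing.
arXiv:2607.28062, 2026.

\bibitem{ERS05}
G.~Even, D.~Rawitz, and S.~Shahar.
Hitting sets when the VC-dimension is small.
\emph{Inf. Process. Lett.}, 95(2):358--362, 2005.

\bibitem{F98}
U.~Feige.
A threshold of $\ln n$ for approximating set cover.
\emph{J. ACM}, 45(4):634--652, 1998.

\bibitem{GL17}
V.~Guruswami and E.~Lee.
Inapproximability of $H$-transversal/packing.
\emph{SIAM J. Discrete Math.}, 31(3), 2017. arXiv:1506.06302.

\bibitem{HW87}
D.~Haussler and E.~Welzl.
$\eps$-nets and simplex range queries.
\emph{Discrete Comput. Geom.}, 2:127--151, 1987.

\bibitem{L08}
S.~Laue.
Geometric set cover and hitting sets for polytopes in $\R^3$.
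In \emph{STACS 2008}, pages 479--490. arXiv:0802.2861.

\bibitem{LY94}
C.~Lund and M.~Yannakakis.
On the hardness of approximating minimization problems.
\emph{J. ACM}, 41(5):960--981, 1994.

\bibitem{MSW90}
J.~Matou\v{s}ek, R.~Seidel, and E.~Welzl.
How to net a lot with little: small $\eps$-nets for disks and halfspaces.
In \emph{SoCG 1990}, pages 16--22.

\bibitem{MR17}
N.~H. Mustafa and S.~Ray.
$\eps$-Mnets: hitting geometric set systems with subsets.
\emph{Discrete Comput. Geom.}, 57(3):625--640, 2017.

\bibitem{MV17}
N.~H. Mustafa and K.~Varadarajan.
Epsilon-approximations and epsilon-nets.
In \emph{Handbook of Discrete and Computational Geometry}, 3rd edition, Chapter~47, 2017. arXiv:1702.03676.

\bibitem{PT13}
J.~Pach and G.~Tardos.
Tight lower bounds for the size of epsilon-nets.
\emph{J. Amer. Math. Soc.}, 26(3):645--658, 2013.

\bibitem{PR08}
E.~Pyrga and S.~Ray.
New existence proofs for $\eps$-nets.
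In \emph{SoCG 2008}, pages 199--207.

\bibitem{R98}
R.~Raz.
A parallel repetition theorem.
\emph{SIAM J. Comput.}, 27(3):763--803, 1998.

\bibitem{RTTV08}
O.~Reingold, L.~Trevisan, M.~Tulsiani, and S.~Vadhan.
Dense subsets of pseudorandom sets.
In \emph{FOCS 2008}, pages 76--85.

\end{thebibliography}

\end{document}
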